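\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\SH}{\operatorname{SH}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\HM}{\operatorname{HM}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\del}{\partial}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Algebraic structures and the growth of Reeb orbits]{Higher algebraic structures and \\ the growth of closed Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that the product and the Lie bracket on symplectic cohomology force a rate of growth for the number of simple closed Reeb orbits, with no nondegeneracy assumption and in every dimension. If symplectic cohomology has infinite rank over the polynomial ring generated by one product or bracket operator, then the reciprocals of the periods have a divergent sum. If its degree zero part contains two algebraically independent elements, then the sum over periods up to $T$ is at least a constant times $\log T$, so that the orbits grow linearly on average. The second result applies to every contact form at infinity of an affine log Calabi-Yau variety of dimension at least two with maximal boundary.
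\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction and summary}

The symplectic cohomology $\SH(M)$ of a Liouville domain $M$ is built from the closed Reeb orbits on $\del M$. It carries a product, a BV operator and a Lie bracket, and none of these depends on the contact form. In \cite{F}, Fabert asked what such structures say about the Reeb flow. He showed that a nontrivial bracket yields a closed orbit and, under further hypotheses, a second one, and he combined this with mirror symmetry to predict closed orbits on the boundary of open Calabi-Yau manifolds. In this paper we prove that the same structures give a lower bound for the \emph{growth} of the number of orbits. \\

Let $\PP$ be the set of simple closed Reeb orbits and let $\ell(\gamma)$ be the period of $\gamma$. We put
$$N(T)=\#\{\gamma\in\PP:\ \ell(\gamma)\le T\},\qquad S(T)=\sum_{\gamma\in\PP,\ \ell(\gamma)\le T}\frac{1}{\ell(\gamma)},$$
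where both may be infinite. For comparison, $S(T)$ grows like $\log\log T$ if the periods are the prime numbers, and like $\log T$ if they are the integers. \\

For a nondegenerate contact form, lower bounds for $N(T)$ follow from counting dimensions, because each orbit contributes at most two generators. A degenerate orbit contributes its local homology, whose dimension can be arbitrarily large. Gromoll and Meyer \cite{GM} discovered, for geodesics, that this dimension stays bounded along the iterates of one orbit. McLean \cite{Mc} and Hryniewicz-Macarini \cite{HM} extended this to Reeb flows and concluded that $\PP$ is infinite whenever the homology is large enough. These theorems give no rate, since the bound depends on the orbit: a very sparse sequence of very degenerate orbits could account for all of the homology. The rates known to us for degenerate flows use either low-dimensional methods, as in Hingston's theorem on the two-sphere \cite{H}, or the fundamental group, as in the theorem of Bangert-Hingston \cite{BH} and its recent extension to Reeb flows by Fernandes-Pering \cite{FP}. \\

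Our results need neither. Throughout, $M$ has dimension $2n$ and the coefficients lie in a field $\IK$ of characteristic zero. The hypotheses below concern only the completion of $M$, so the conclusions hold for \emph{every} contact form defining the given cooriented contact structure on $\del M$.

\begin{theorem}\label{A}
Let $a\in\SH(M)$, and let $D$ be one of the operators $x\mapsto a\cdot x$ and $x\mapsto[a,x]$. If $\SH(M)$ has infinite rank as a $\IK[D]$-module, then
$$\sum_{\gamma\in\PP}\frac1{\ell(\gamma)}=\infty.$$
In particular $\limsup_{T\to\infty}N(T)\,(\log T)(\log\log T)^{1+\epsilon}/T=\infty$ for every $\epsilon>0$.
\end{theorem}

The hypothesis holds, for instance, if $\SH(M)$ contains a polynomial ring in two variables. Infinite rank cannot be weakened to positive rank. Indeed, $\SH(T^*S^3)$ is free of rank two over a polynomial ring in one variable, and Katok's Finsler metrics on $S^3$ have finitely many closed geodesics \cite{K}. \\

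For open Calabi-Yau manifolds we obtain more. We write $c(x)$ for the least action needed to represent a class $x$, see section 1.

\begin{theorem}\label{B}
Assume that $c_1(M)=0$ and that $a,b\in\SH^0(M)$ are algebraically independent. Then $c(a)>0$ and
$$\liminf_{T\to\infty}\frac{S(T)}{\log T}\;\ge\;\frac{1}{c(a)\,\bigl(1+\log(2n-1)\bigr)}.$$
The same number is a lower bound for $\limsup_{T\to\infty}N(T)/T$.
\end{theorem}

The hypothesis can be detected by four Lie brackets. This gives a quantitative counterpart of the existence theorems in \cite{F}.

\begin{corollary}\label{bracket}
Assume that $c_1(M)=0$ and that there are $a,b\in\SH^0(M)$ and $\xi,\eta\in\SH^1(M)$ such that $[\xi,a]\cdot[\eta,b]-[\xi,b]\cdot[\eta,a]$ is not nilpotent. Then the conclusion of theorem \ref{B} holds.
\end{corollary}

Mirror symmetry predicts that $\SH^0(M)$ is the ring of functions on the mirror. By work of Ganatra and Pomerleano \cite{GP}, \cite{P}, enough of this prediction is known to give an unconditional statement.

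\begin{corollary}\label{logCY}
Let $\overline M$ be a smooth complex projective variety of dimension $n\ge2$. Let $Z$ be an anticanonical simple normal crossings divisor which supports an ample divisor and has a zero-dimensional stratum. Then for every contact form at infinity of $\overline M\setminus Z$ there is $\kappa>0$ such that $S(T)\ge\kappa\log T$ for all large $T$.
\end{corollary}

In section 4 we prove bounds with higher exponents when degrees or homology classes are available. In section 6 we prove that $\sum1/\ell(\gamma)=\infty$ for all Reeb flows on a class of simply connected unit cotangent bundles. \\

The proofs are short, and rest on two observations. The first is that an algebraic operation prevents the homology from concentrating at a few action values: \emph{every} action interval of a fixed length, far enough out, must carry a lot of homology. Since an orbit of period $\ell$ visits only a proportion of order $1/\ell$ of these intervals, its size no longer matters. The second is that an orbit can make a large contribution to $\SH^0$ only for iteration numbers in a range whose endpoints have ratio at most $2n-1$. Each new scale of action therefore requires new orbits.

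The linear algebra behind the first observation is familiar from the theory of Gelfand-Kirillov dimension \cite{KL}. The subadditivity of action under products has been used in dynamics by Hingston-Rademacher \cite{HR} and Alves-Meiwes \cite{AM}, among others. The second observation refines the description of symplectically degenerate maxima in \cite{G}, \cite{GG1}, \cite{GHHM}. \\

We should say where these results fall short. In corollary \ref{logCY} one expects $N(T)$ to grow like $T^n$ at least. We prove only linear growth, and only on logarithmic average; see remark \ref{limit}. Our method also says nothing when $\SH(M)$ is small. In particular it does not decide whether every star-shaped hypersurface in $\IR^{2n}$ carries two closed orbits, see \cite{CGG}.

\section{Symplectic cohomology and local Floer homology}

\noindent\emph{The action filtration}\\

We collect the published results that we use. For $T>0$ not the period of a closed Reeb orbit, let $\SH^{<T}(M)$ be the Floer cohomology of a Hamiltonian of slope $T$ at infinity. It is finite-dimensional, and $\SH(M)$ is the direct limit of these groups. For $x\in\SH(M)$ and $T\ge0$ we set
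$$c(x)=\inf\{T>0:\ x\text{ comes from }\SH^{<T}(M)\},\qquad F_T=\{x:\ c(x)\le T\}.$$
The $F_T$ are finite-dimensional subspaces which exhaust $\SH(M)$. The space $F_0$ is the image of $H^*(M)$ and contains the unit.

The pair-of-pants product adds slopes, the BV operator $\Delta$ preserves them, and the bracket measures the failure of $\Delta$ to be a derivation, see \cite{A}, \cite{R}, \cite{Se}. Hence
\begin{equation}\label{sub}
c(x\cdot y)\le c(x)+c(y),\qquad c([x,y])\le c(x)+c(y).
\end{equation}

All groups are graded by the homology classes of loops in $H_1(M;\IQ)$. If $c_1(M)=0$, we fix a trivialization of the canonical bundle and obtain in addition a $\IZ$-grading. We write $\SH_j=\SH^{n-j}$, so that $j$ is the Conley-Zehnder grading and the unit lies in $\SH^0=\SH_n$. Each $\gamma\in\PP$ then has a mean index $\delta(\gamma)\in\IR$, and its $k$-th iterate $\gamma^k$ has mean index $k\delta(\gamma)$. \\

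\noindent\emph{Isolated orbits}\\

If $N(T)=\infty$ for some $T$, then $S(T)=\infty$ and all our statements are trivially true. \emph{We therefore assume from now on that $N(T)$ is finite for every $T$.} Then every iterate $\gamma^k$ is an isolated closed orbit and has a local symplectic homology $\SH(\gamma^k)$. Let $\phi_\gamma$ be the Poincar\'e return map of $\gamma$, a germ of a symplectomorphism of $\IR^{2n-2}$, and let $\HF(\phi_\gamma^k)$ be the local Floer homology of its $k$-th power.

We use the following four facts. For the first two see \cite{Mc}, \cite{HM}, \cite{GG2} and the summary in (\cite{CGG}, section 2). For the last two see \cite{GG1}. Statements involving degrees assume $c_1(M)=0$.

\begin{itemize}
\item[(L1)] When $T$ crosses a period, the cone of the continuation map on $\SH^{<T}(M)$ is the sum of the local homologies of the orbits with that period. Consequently, for $0\le T<T'$,
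$$\dim F_{T'}-\dim F_T\;\le\sum_{T<k\ell(\gamma)\le T'}\dim\SH(\gamma^k),$$
where the sum is over pairs $(\gamma,k)\in\PP\times\IN$. The same inequality holds separately in each degree and each homology class.
\item[(L2)] $\dim\SH_j(\gamma^k)\le\dim\HF_j(\phi_\gamma^k)+\dim\HF_{j-1}(\phi_\gamma^k)$. Without the grading, $\dim\SH(\gamma^k)\le2\dim\HF(\phi_\gamma^k)$.
\item[(L3)] For each $\gamma$, the dimension of $\HF(\phi^k_\gamma)$ is bounded independently of $k$.
\item[(L4)] Let $2m$ be the algebraic multiplicity of the eigenvalue $1$ of $d\phi_\gamma^k$. Then there are a function $f$ on $\IR^{2m}$ with an isolated critical point at the origin and an integer $\mu$ with $|\mu-k\delta(\gamma)|\le n-1-m$ such that
$$\HF_j(\phi^k_\gamma)\;\cong\;\HM_{j-\mu+m}(f).$$
\end{itemize}

In (L4), the germ is deformed into the product of a nondegenerate germ and a totally degenerate one, and $f$ is a generating function of the latter. The local Morse homology $\HM_i(f)$ vanishes unless $0\le i\le 2m$. The top group $\HM_{2m}(f)$ is $\IK$ at a local maximum and zero otherwise, see \cite{Ch}.

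By (L2) and (L3) the number
$$r(\gamma)=\sup_k\dim\SH(\gamma^k)$$
is finite for each $\gamma$. We have no control over its dependence on $\gamma$.

\begin{lemma}\label{local}
Assume that $c_1(M)=0$.
\begin{enumerate}
\item If $\SH_j(\gamma^k)\ne0$, then $k\delta(\gamma)-n+1\le j\le k\delta(\gamma)+n$.
\item If $\SH^0(\gamma^k)\neq0$, then $0\le k\delta(\gamma)\le2n-1$.
\item If $k\delta(\gamma)<1$, then $\dim\SH^0(\gamma^k)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (L4), $\HF_j(\phi_\gamma^k)\neq0$ implies $|j-\mu|\le m$, and hence $|j-k\delta(\gamma)|\le n-1$. Together with (L2) this gives (1), and (2) is the case $j=n$.

Now let $k\delta(\gamma)<1$. Then $\HF_n(\phi^k_\gamma)=0$ by the bound just proved. Moreover $\mu<n-m$, so that $\mu\le n-1-m$. Therefore $\HF_{n-1}(\phi^k_\gamma)=\HM_i(f)$ with $i=n-1-\mu+m\ge2m$, and this group has dimension at most one. Now (3) follows from (L2).
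\end{proof}

\section{Algebraic operations and action windows}

We now show that an operator which raises the action by a bounded amount spreads the homology over the whole action axis.

\begin{lemma}\label{linear}
Let $V$ be a finite-dimensional subspace of a $\IK[D]$-module. Then
$$\dim(V+DV)-\dim V\;\ge\;\rank_{\IK[D]}\bigl(\IK[D]\,V\bigr).$$
\end{lemma}

\begin{proof}
Let $e$ be the left-hand side and $\rho$ the right-hand side, and put $V_i=V+DV+\ldots+D^iV$. For $i\ge1$ the operator $D$ induces a surjection $V_i/V_{i-1}\to V_{i+1}/V_i$. Hence $\dim V_i\le\dim V+ie$. On the other hand, $V$ contains $\rho$ vectors which are linearly independent over $\IK[D]$, so that $\dim V_i\ge(i+1)\rho$. Letting $i\to\infty$ gives $e\ge\rho$.
\end{proof}

By a \emph{component} we mean either all of $\SH(M)$, or its part $E$ of a given degree, or its part of a given degree and homology class. We write $\SH(\gamma^k)_E$ for the corresponding part of the local homology.

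\begin{proposition}\label{window}
Let $E$ be a component and $C>0$. Let $D:E\to E$ be a linear map with $c(Dx)\le c(x)+C$ for all $x\in E$. Denote by $\rho(T)$ the rank of the $\IK[D]$-module generated by $E\cap F_T$. Then for every $T\ge0$,
$$\sum_{T<k\ell(\gamma)\le T+C}\dim\SH(\gamma^k)_E\;\ge\;\rho(T).$$
\end{proposition}

\begin{proof}
For $V=E\cap F_T$ we have $V+DV\subset E\cap F_{T+C}$. By lemma \ref{linear} it follows that $\dim(E\cap F_{T+C})-\dim(E\cap F_T)\ge\rho(T)$. Now apply (L1).
\end{proof}

Once $C$ is chosen, we call $I_j=((j-1)C,jC]$ the $j$-th \emph{window}, and we say that a pair $(\gamma,k)$ lies in $I_j$ if $k\ell(\gamma)\in I_j$. We will repeatedly use that the simple orbit $\gamma$ has at most $T/\ell(\gamma)$ iterates of period at most $T$.

\section{Higher structures and Reeb dynamics}

\noindent\emph{Divergence of the sum of reciprocal periods}

\begin{proof}[Proof of theorem \ref{A}]
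Choose $C>c(a)$. By (\ref{sub}), proposition \ref{window} applies to $D$ and $E=\SH(M)$. Since the $F_T$ exhaust $\SH(M)$, which has infinite rank, we have $\rho(T)\to\infty$.

Fix $L>0$, and call $\gamma\in\PP$ \emph{short} if $\ell(\gamma)\le L$ and \emph{long} otherwise. There are finitely many short orbits. In any window, the local homologies of their iterates have total dimension at most
$$B=\sum_{\gamma\text{ short}}\Bigl(\frac{C}{\ell(\gamma)}+1\Bigr)\,r(\gamma)<\infty .$$
Choose $j_0$ such that $\rho((j-1)C)>B$ for all $j>j_0$. By proposition \ref{window}, every window $I_j$ with $j>j_0$ contains an iterate of a long orbit. Counting the iterates of period at most $JC$, we obtain
$$J-j_0\;\le\;\sum_{\gamma\text{ long}}\frac{JC}{\ell(\gamma)}\qquad\text{for all }J>j_0 .$$
Letting $J\to\infty$ gives $\sum_{\ell(\gamma)>L}1/\ell(\gamma)\ge1/C$. Since $L$ was arbitrary, the tails of the series do not tend to zero, and the series diverges.

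The last assertion follows from the partial summation formula
\begin{equation}\label{abel}
S(T)=\frac{N(T)}{T}+\int_0^T\frac{N(t)}{t^2}\,dt,
\end{equation}
because $1/\bigl(t\log t\,(\log\log t)^{1+\epsilon}\bigr)$ is integrable at infinity.
\end{proof}

\noindent\emph{Linear growth}\\

In the proof above, the same long orbits may serve a huge range of windows before their local homology is used up. In degree zero this is ruled out by lemma \ref{local}.

\begin{proof}[Proof of theorem \ref{B}]
If $c(a)$ were zero, then (\ref{sub}) would give $\IK[a]\subset F_0$, which is impossible since $F_0$ is finite-dimensional. So $C:=c(a)$ is positive. We apply proposition \ref{window} to $E=\SH^0(M)$, with $D$ the multiplication by $a$. For every $R\in\IN$ the elements $1,b,\ldots,b^{R-1}$ are linearly independent over $\IK[a]$ and lie in $F_{Rc(b)}$. Hence
\begin{equation}\label{rank}
\rho(t)\ge R\qquad\text{for }t\ge R\,c(b).
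\end{equation}

Let $T$ be large, and put
$$R=\lceil(\log T)^2\rceil,\qquad j_0=\lceil R\,c(b)/C\rceil+1,\qquad J=\lfloor T/C\rfloor .$$
Call a pair $(\gamma,k)$ \emph{slow} if $0\le k\delta(\gamma)<1$, and \emph{fast} if $1\le k\delta(\gamma)\le2n-1$. By lemma \ref{local}, only slow and fast pairs have local homology in $\SH^0$, and a slow pair has at most one dimension of it. So proposition \ref{window} and (\ref{rank}) show that \emph{each window $I_j$ with $j\ge j_0$ contains either a fast pair or at least $R$ slow pairs.}

We give each pair the weight
$$w(\gamma,k)=\begin{cases}\dfrac{1}{k\ell(\gamma)}&\text{if it is fast,}\\[3mm]\dfrac1{R\,k\ell(\gamma)}&\text{if it is slow,}\\[3mm]0&\text{otherwise.}\end{cases}$$
Then the pairs in $I_j$ have total weight at least $1/(jC)$ for $j\ge j_0$. Summing over $j_0\le j\le J$, we get
\begin{equation}\label{lower}
\sum_{k\ell(\gamma)\le T}w(\gamma,k)\;\ge\;\frac1C\log\frac{J}{j_0}\;=\;\frac{\log T}{C}\,(1-o(1)).
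\end{equation}

We now estimate the same sum one simple orbit at a time. Suppose that $\gamma$ has fast iterates, and let $k_-$ and $k_+$ be the least and the greatest $k$ for which $(\gamma,k)$ is fast. Then $k_+/k_-\le2n-1$, and therefore
$$\sum_{k=k_-}^{k_+}\frac1k\;\le\;\frac1{k_-}+\log\frac{k_+}{k_-}\;\le\;1+\log(2n-1).$$
For the slow iterates, let $\ell_0>0$ be the shortest period. The sum of $1/k$ over all $k\le T/\ell(\gamma)$ is at most $1+\log(T/\ell_0)$. Altogether,
\begin{equation}\label{upper}
\sum_{k\ell(\gamma)\le T}w(\gamma,k)\;\le\;S(T)\Bigl(1+\log(2n-1)+\frac{1+\log(T/\ell_0)}{R}\Bigr).
\end{equation}
The last term in the bracket tends to zero as $T\to\infty$. Comparing (\ref{lower}) with (\ref{upper}) proves the bound for $S(T)$.

Finally, if $N(t)\le\kappa t$ for all large $t$, then (\ref{abel}) gives $S(T)\le\kappa\log T+O(1)$. This proves the bound for $\limsup N(T)/T$.
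\end{proof}

\begin{remark}\label{limit}
The argument produces one orbit per window and cannot produce more. In a polynomial ring filtered by degree, all jumps of the filtration occur at the integers, and nothing we have used forbids a single fast orbit from carrying an entire jump. To approach the growth $T^n$ one would have to bound the number of classes that one degenerate orbit can carry. We do not know how to do this.
\end{remark}

\section{Lie brackets and homology classes}

\noindent\emph{A Jacobian criterion}

\begin{proof}[Proof of corollary \ref{bracket}]
The operators $\del_\xi=[\xi,\cdot]$ and $\del_\eta=[\eta,\cdot]$ are derivations of the commutative ring $\SH^0(M)$. Put $\theta=\del_\xi a\,\del_\eta b-\del_\xi b\,\del_\eta a$ and consider the ideal
$$I=\{P\in\IK[X,Y]:\ \theta^sP(a,b)=0\text{ for some }s\ge1\}.$$
Since $\theta$ is not nilpotent, $I$ does not contain $1$.

Suppose that $\theta^sP(a,b)=0$. Applying $\del_\xi$ and multiplying by $\theta$ gives
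$$\theta^{s+1}\bigl(P_X(a,b)\,\del_\xi a+P_Y(a,b)\,\del_\xi b\bigr)=0,$$
and the same holds with $\eta$ in place of $\xi$. By Cramer's rule, $\theta^{s+2}$ annihilates both $P_X(a,b)$ and $P_Y(a,b)$. So $I$ is closed under partial derivatives. In characteristic zero a nonzero ideal with this property contains $1$, hence $I=0$. Thus $a$ and $b$ are algebraically independent, and theorem \ref{B} applies.
\end{proof}

\noindent\emph{Higher exponents}\\

Fabert's second orbit is found by looking at homology classes. If degrees and homology classes separate the elements of an $r$-dimensional family, then they alone show that the number of orbits grows with exponent $r$. The windows add one to this exponent.

\begin{proposition}\label{higher}
Assume that $c_1(M)=0$. Let $a,b_1,\ldots,b_r$, with $r\ge1$, be algebraically independent elements of even degree, homogeneous for the grading by $\IZ\oplus H_1(M;\IQ)$. Suppose that $a$ has grading zero and that the gradings of $b_1,\ldots,b_r$ are linearly independent. Then there is $\kappa>0$ such that $S(T)\ge\kappa T^r$ for all large $T$. In particular $\limsup N(T)/T^{r+1}>0$.
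\end{proposition}

\begin{proof}
Choose $C>c(a)$ and $K>c(b_1)+\ldots+c(b_r)$. Let $\nu\in\IN^r$ have all entries at most $T/2K$, and let $E_\nu$ be the component containing $b^\nu=b_1^{\nu_1}\cdots b_r^{\nu_r}$. Multiplication by $a$ preserves $E_\nu$. The element $b^\nu$ lies in $F_{T/2}$ and generates a free $\IK[a]$-module. By proposition \ref{window}, every window contained in $(T/2,T]$ therefore contains a pair $(\gamma,k)$ with $\SH(\gamma^k)_{E_\nu}\ne0$.

The number of choices for $\nu$ and the window is at least a positive constant times $T^{r+1}$. A given pair lies in one window and one homology class, and by lemma \ref{local} its local homology occupies at most $2n$ degrees. Since different $\nu$ give different components, the pair accounts for at most $2n$ of the choices. There are at most $T\,S(T)$ pairs of period at most $T$, which gives the bound for $S(T)$. The last claim follows from (\ref{abel}).
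\end{proof}

Theorem \ref{B} deals with the case $r=0$, in which this count gives only a constant.

\section{Relation with mirror symmetry}

Suppose that an open Calabi-Yau manifold $M$ has a mirror $M^\vee$, in the sense that $\SH^*(M)$ is isomorphic as a ring to the cohomology of polyvector fields on $M^\vee$. Then $\SH^0(M)$ is the ring of regular functions on $M^\vee$. If $M^\vee$ has two algebraically independent functions, for example if it is an affine variety of dimension at least two, theorem \ref{B} shows that every Reeb flow on $\del M$ satisfies $S(T)\ge\kappa\log T$ for some $\kappa>0$ and all large $T$. \\

For log Calabi-Yau varieties we can dispense with the mirror. Let $(\overline M,Z)$ be as in corollary \ref{logCY} and let $M=\overline M\setminus Z$. We grade $\SH^*(M)$ by means of the volume form with simple poles along $Z$. Pomerleano \cite{P}, building on \cite{GP}, proved that $\SH^0(M)$ has an increasing multiplicative filtration whose associated graded ring is the Stanley-Reisner ring of the dual intersection complex of $Z$.

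\begin{proof}[Proof of corollary \ref{logCY}]
Choose a zero-dimensional stratum of $Z$. It corresponds to a cell of the dual complex with $n$ vertices, and restriction to this cell maps the Stanley-Reisner ring onto a polynomial ring in $n$ variables. Since $n\ge2$, the generators belonging to two of these vertices are homogeneous and algebraically independent. Let $a,b\in\SH^0(M)$ be lifts of them. If $P(a,b)=0$ for some polynomial $P\neq0$, then the part of $P$ of highest weight would be a relation in the associated graded ring. So $a$ and $b$ are algebraically independent.

Every contact form at infinity is, up to scaling, induced on the boundary of a Liouville domain with the same completion, and the ring $\SH^0$ depends only on the completion. Now apply theorem \ref{B}.
\end{proof}

Note that the filtration in \cite{P} comes from one particular contact form, and is used only to find $a$ and $b$. The filtration $F_T$ to which we apply proposition \ref{window} belongs to the given form, about which we know nothing beyond (\ref{sub}).

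\section{Applications to cotangent bundles}

For cotangent bundles of simply connected manifolds, the degree can take over the role of the action windows. This gives a quantitative form of the Gromoll-Meyer theorem. Let $\LL Q$ be the free loop space of $Q$, and let $\beta_i$ be its rational Betti numbers.

\begin{theorem}\label{C}
Let $Q$ be a closed simply connected spin manifold. Assume that $\beta_i\to\infty$ along a set $I\subset\IN$ of positive upper density. Then $\sum_{\gamma\in\PP}1/\ell(\gamma)=\infty$ for every contact form defining the standard contact structure on the unit cotangent bundle of $Q$. In particular this holds for the prime closed geodesics of every Finsler metric on $Q$.
\end{theorem}

\begin{proof}
By Viterbo's theorem, $\SH_i(T^*Q)\cong H_i(\LL Q)$, see \cite{A}. For a Riemannian metric this isomorphism matches the action with the length of loops, see \cite{W}. By Gromov's theorem \cite{Gr}, the classes in $H_i(\LL Q)$, $i\ge1$, are represented by families of loops of length at most a constant times $i$. A change of contact form changes $c$ by a bounded factor. So there is $K>0$ with $\SH_i(T^*Q)\subset F_{Ki}$ for all $i\ge1$. Since $F_0$ has no elements of degree $i>n$, (L1) gives
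\begin{equation}\label{betti}
\sum_{k\ell(\gamma)\le Ki}\dim\SH_i(\gamma^k)\;\ge\;\beta_i\qquad\text{for }i>n.
\end{equation}

Fix $L$, and define short and long orbits as in the proof of theorem \ref{A}. By lemma \ref{local}, a short orbit with $\delta(\gamma)\le0$ does not contribute to (\ref{betti}). One with $\delta(\gamma)>0$ contributes at most $(2n/\delta(\gamma)+1)\,r(\gamma)$. So the total contribution of the short orbits is bounded independently of $i$. It follows that for all large $i\in I$ there is an iterate $\gamma^k$ of a long orbit with $k\ell(\gamma)\le Ki$ and $\SH_i(\gamma^k)\neq0$.

Each iterate has local homology in at most $2n$ degrees. Therefore
$$\#(I\cap[1,J])-O(1)\;\le\;2n\sum_{\gamma\text{ long}}\frac{KJ}{\ell(\gamma)}$$
as $J\to\infty$. If $\sigma>0$ is the upper density of $I$, we obtain $\sum_{\ell(\gamma)>L}1/\ell(\gamma)\ge\sigma/(2nK)$. This holds for every $L$, so the series diverges.
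\end{proof}

The hypothesis can be checked with the classes of Vigu\'e-Poirrier and Sullivan \cite{VS}. Recall that if $\Lambda V$ is the minimal model of $Q$, then $\LL Q$ has the model $\Lambda(V\oplus\overline V)$ with $d\bar v=-s(dv)$, where $s$ is the derivation of degree $-1$ with $s(v)=\bar v$ and $s(\bar v)=0$. By minimality, all coboundaries lie in the ideal generated by $V$.

\begin{corollary}
The conclusion of theorem \ref{C} holds if the closed simply connected spin manifold $Q$ is
\begin{enumerate}
\item a homogeneous space of a compact Lie group whose rational cohomology ring needs at least two generators, or
\item a product of two closed manifolds of positive dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) the minimal model is pure: its even generators $x_1,\ldots,x_m$ are closed, and the differentials of its odd generators are polynomials in the $x_i$. There are at least two odd generators $y_1,y_2$, see \cite{VS}. The elements $\bar x_1\cdots\bar x_m\,\bar y_1^{\,u}\,\bar y_2^{\,v}$, $u,v\ge0$, are cocycles, and they are linearly independent modulo the ideal generated by $V$. So they are linearly independent in cohomology. If $p$ and $q$ are the degrees of $\bar y_1$ and $\bar y_2$, and $i_0$ is the degree of $\bar x_1\cdots\bar x_m$, then $\beta_{i_0+pqj}\ge j+1$ for all $j$.

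In case (2), take for each factor an odd generator $y$ of least degree and the even generators $x_1,\ldots,x_m$ of smaller degree. The $x_i$ are closed and $dy$ is a polynomial in them, so the classes $\bar x_1\cdots\bar x_m\,\bar y^{\,u}$ are nonzero for the same reason. The K\"unneth formula then gives a bound of the same form as in case (1).
\end{proof}

\end{document}
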